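# Abhyankar's inertia conjecture for finite groups of Lie type

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $k$ be an algebraically closed field of characteristic $p$. Let $G$ be a simply connected almost simple group over $k$, and let $F$ be the Frobenius map of an $\mathbf F_q$-structure on it. He and Lusztig [HL] extended Steinberg's cross-section [St] to every elliptic Weyl group element $w$ of minimal length in its class. By the Frobenius form of their theorem [HL, 3.6, 4.3], the Deligne–Lusztig variety $\tilde X_w$ is, up to a purely inseparable map, the inverse image of an affine space in $G$ under the Lang map.

Thus $\tilde X_w$ is an étale $G^F$-cover of an affine space, and all its ramification lies at infinity. In rank one it is a cover of the affine line. Starting from these rank one covers, we determine, for $q\ge4$, which subgroups of $G^F$ can be the inertia group at infinity of a connected étale $G^F$-cover of the line.

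**0.2.** The question makes sense for any finite group $H$. An inertia group has the form $I=P\rtimes C$, where $P$ is a $p$-group and $C$ is cyclic of order prime to $p$. The affine line has no nontrivial tame covers, so the conjugates of $P$ generate $H$. *Abhyankar's inertia conjecture* ([Ab, §16], [HOPS, §4]) asserts that every subgroup $I$ with these two properties occurs. We prove it in the following cases:

(i) $H$ is $G^F$ or a central quotient of it, and $q\ge4$;

(ii) $H$ is any finite group whose order is divisible by $p$ but not by $p^2$;

(iii) $H$ is simple, and its Sylow $p$-subgroups are cyclic or intersect trivially.

For $p\ge5$, case (i) contains all finite simple groups of Lie type in characteristic $p$. It is Theorem 3.1. Cases (ii) and (iii) follow from Theorem 3.5. We do not prove the conjecture for all finite groups. In particular, we leave open the groups $G^F$ with $q=2,3$ that do not fall under (ii) or (iii).

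**0.3.** Nori [No] realized $G^F$ as the group of an étale cover of the line. Raynaud [Ra] realized every group generated by its $p$-subgroups, with a Sylow subgroup as inertia group. Harbater [Ha1] showed that the wild part of an inertia group can be enlarged. The difficulty is to make the wild part small and to prescribe the tame part.

Bouw and Wewers [BW] proved the conjecture for $PSL_2(p)$ and $A_p$. Muskat and Pries [MP], Das and Kumar [DK] and Das [Da] treated some alternating groups of degree close to $p$, under conditions on $p$. The paper [DK] also treats the case $C=1$ for alternating groups in odd characteristic. Obus [Ob] realized many inertia groups in $PSL_2(\ell)$. To our knowledge (i), (ii) and (iii) were open apart from such special cases.

**0.4.** We glue covers on a non-archimedean line, using Runge approximation for $p$-groups as Raynaud did. Proposition 1.3 allows the wild inertia to be confined to any subgroup that generates the $p$-group normally. It refines the solution of embedding problems with $p$-group kernel (compare [Ha2]).

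To prescribe the tame part, we carry the Riemann existence theorem into characteristic $p$ by Scholze's tilting [Sc]. This creates extra branch points, which we then remove. For groups of Lie type we remove them with the rank one cross-sections. For Theorem 3.5 we change the absolute value of the ground field and estimate a discriminant. The estimate is a form of the convexity found by Lütkebohmert [Lü]. Degenerations in equal characteristic were used for related purposes by Pries [Pr].

## 1. Torsors on a non-archimedean line

**1.1.** Let $\mathbf K$ be an algebraically closed field of characteristic $p$, complete for a nontrivial absolute value. We work on the Berkovich line $\mathbf P^1$ over $\mathbf K$; see [Be], [BGR] for the foundations. A $p'$-element is an element of order prime to $p$.

A *torsor* is an étale torsor under a finite group; it need not be connected. Its *monodromy group* is the stabilizer of a component. A torsor on a punctured neighbourhood of a $\mathbf K$-point is always required to extend to a finite cover of the neighbourhood. On a small punctured disc it is then induced from a connected torsor under an inertia group. Torsors glue along open sets, and finite covers of $\mathbf P^1$ are algebraic. For $m$ prime to $p$, a $\mathbf Z/m$-torsor on an annulus with coordinate $s$ has an equation $u^m=s^j$.

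Let $D_1,\dots,D_n$ be open discs, contained in pairwise disjoint closed discs $D_i^+$ of larger radius. We call $X=\mathbf P^1-\bigcup D_i$ a *domain*, and we call the annuli $D_i^+-D_i$ its *collars*. We assume $n\ge1$. This is harmless, since one can always remove a disc over which the torsors at hand are trivial.

Let $E$ be the union of the collars and, possibly, of finitely many further disjoint closed discs in $X$. Let $b\in X-E$ be a $\mathbf K$-point. Let $s$ be a coordinate with its zero at $b$ and its pole in $D_1$. Put $R=\mathcal O(X)[1/s]$ and $L=\mathbf K((s))$. Torsors on $X-b$ are the same as étale torsors on $\operatorname{Spec}R$.

Let $Z$ be a torsor on $X-b$, and let $V$ be a finite $\mathbf F_p$-representation of its group. They define a sheaf $\mathcal V$. A subspace $V_0\subset V$ that is stable under an inertia group at $b$ defines a subsheaf $\mathcal V_0$ over $L$.

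**Proposition 1.2.** *Assume either that $V_0=V$, or that $V_0$ generates the representation $V$ and $Z$ is connected over $X-E-b$. Then the map*
$$H^1(R,\mathcal V)\longrightarrow H^1(E,\mathcal V)\times H^1(L,\mathcal V/\mathcal V_0)$$
*is surjective.*

Let $M=(\mathcal V\otimes\mathcal O)(R)$. This is a free module over the principal ideal domain $R$, say of rank $r$, and it carries a $p$-linear map $\varphi$. For $S=R$, $\mathcal O(E)$ or $L$, Artin–Schreier theory gives
$$H^1(S,\mathcal V)=M_S/(\varphi-1)M_S,\qquad H^2(S,\mathcal V)=0.$$
Let $M_0\subset M_L$ be the subspace defined by $\mathcal V_0$.

Small elements of $M_{\mathcal O(E)}$ or of $M_L$ lie in the image of $\varphi-1$, since $\sum\varphi^j$ converges on them. After multiplying a basis of $M$ by a power of $s$, we may assume that its $\mathbf K[[s]]$-span $\Lambda$ lies in $(\varphi-1)M_L$. Every element of $M_L$ is congruent modulo $\Lambda$ to an element of $M$. It therefore suffices to prove that $M'=M\cap(M_0+\Lambda)$ is dense in $M_{\mathcal O(E)}=\mathcal O(E)^r$. Note that $M'$ contains $\mathcal O(X)^r$ and the polar part of every element of $M_0$.

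The Banach space $\mathcal O(E)^r$ is of countable type. So it is enough to show that a continuous functional $\lambda=(\lambda_1,\dots,\lambda_r)$ which kills $M'$ is zero. The functions
$$f_i(z)=\lambda_i\big((s-z)^{-1}\big)$$
are analytic on $X-E$. Their Taylor coefficients at $b$ are the numbers $\lambda_i(s^{-j-1})$. Hence $\operatorname{Res}_b\sum f_im_i\,ds=0$ for all $(m_i)\in M_0$. Since $M_0$ is an $L$-vector space, it follows that $\sum f_im_i=0$.

If $V_0=V$, this gives $f_i=0$ for all $i$. In the other case, regard $f=(f_i)$ as an equivariant function with values in $V^*\otimes\mathbf K$ on the part of $Z$ over $X-E-b$. For $v\in V_0$, the function $\langle f,v\rangle$ vanishes near a point over $b$, and so everywhere by connectedness. By equivariance the same holds for all translates of $v$. Again $f=0$.

Thus $\lambda$ kills all rational functions with poles in $X-E$, and it also kills $\mathcal O(X)^r$. Together these span a dense subspace of $\mathcal O(E)^r$. So $\lambda=0$, and the proposition follows.

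**Proposition 1.3.** *Let $N$ be a normal $p$-subgroup of a finite group $\Gamma$. Let $P$ be a subgroup of $N$, and let $c\in\Gamma$ be a $p'$-element that normalizes $P$. Let $Z$ be a $\Gamma/N$-torsor on $X-b$ having the image of $\langle c\rangle$ as an inertia group at $b$. Let $\tau$ be a $\Gamma$-torsor on $E$ with $\tau/N\cong Z|_E$.*

*Assume either that $P=N$, or that the $\Gamma$-conjugates of $P$ generate $N$ and $Z$ is connected over $X-E-b$. Then there is a $\Gamma$-torsor $Y$ on $X-b$ with $Y/N\cong Z$ and $Y|_E\cong\tau$, which has an inertia group at $b$ contained in $P\langle c\rangle$.*

Let $N_0$ be the subgroup generated by the $N$-conjugates of $P$. Put $N^1=N$ and $N^{j+1}=[N^j,N](N^j)^p$. We show:

(a) *the $\Gamma$-conjugates of $N_0\cap N^j$ generate $N^j$ modulo $N^{j+1}$.*

For $j=1$ this is part of the hypothesis. If it holds for $j$, then $N^{j+1}$ is generated modulo $N^{j+2}$ by elements $[x,y]$ and $x^p$, where $y\in N$ and $x$ lies in a conjugate of $N_0\cap N^j$. These elements lie in the same conjugate of $N_0$, since $N_0$ is normal in $N$. This proves (a). Next we show:

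(b) *there is a torsor $Y$ as required, except that its inertia group is only contained in $N_0\langle c\rangle$.*

Suppose that the quotient $Y_j$ with group $\Gamma/N^j$ has been constructed; we start with $Y_1=Z$. Put $V=N^j/N^{j+1}$. The group $N$ acts trivially on $V$, so $V$ and $Z$ define a sheaf $\mathcal V$.

By the vanishing of $H^2$, the torsor $Y_j$ lifts to $\Gamma/N^{j+1}$ over $R$. Over $L$ it also has a lift induced from the image of $N_0\langle c\rangle$. Over $E$ it has the lift $\tau/N^{j+1}$. Over each of these bases, the lifts are permuted transitively by $H^1(\cdot,\mathcal V)$.

Let $V_0$ be the image of $N_0\cap N^j$ in $V$. By (a) and 1.2 we can twist the global lift so that it agrees with the given lift over $E$, and differs from the chosen lift over $L$ by a class coming from $\mathcal V_0$. The result is $Y_{j+1}$. This proves (b).

If $P=N$ we are done. Otherwise $N_0\ne N$, since $N$ is a $p$-group, and we argue by induction on $|N|$. Choose a closed disc $\Delta\subset X-E$ around $b$ on which $Z$ is induced from $\langle c\rangle$. Regard $\Delta$ as a domain, with collar $A$. Choose a small closed disc $\Delta'\subset\Delta-A-b$, over which $Z$ is trivial. There is a connected $N$-torsor on $\Delta'$, because $H^1(\Delta',\mathbf F_p)$ is infinite and $\Delta'$ has $p$-cohomological dimension one.

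Apply (b) with $E\cup\Delta'$ in place of $E$, prescribing over $\Delta'$ the $\Gamma$-torsor induced from this $N$-torsor. Over $\Delta-b$ the resulting torsor $Y$ is induced from a torsor $Y_0$ under $\Gamma_0=N\langle c\rangle$, with an inertia group in $N_0\langle c\rangle$. Its monodromy group over $\Delta-A-b$ contains $N$ and maps onto $\Gamma_0/N$. So $Y_0$ is connected there.

The induction hypothesis now applies on $\Delta$ to the groups $\Gamma_0,N_0,P$ and the torsors $Y_0/N_0$ and $Y_0|_A$. We replace $Y_0$ by the torsor it provides, gluing along $A$. This completes the proof.

**1.4.** Let $I=P\rtimes\langle c\rangle$ be a subgroup of the group of a torsor $Y$, where $P$ is a $p$-group and $c$ is a $p'$-element. The following is a form of Harbater's enlargement of inertia.

(a) *Suppose that $Y$ has an inertia group $J\subset I$ at $b$ with $JP=I$. Then $Y$ can be changed in a small disc around $b$ so that $I$ becomes an inertia group. The monodromy group does not decrease.*

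On a small closed disc, $Y$ is induced from a $J$-torsor which is connected over the collar. We run the proof of 1.3(b) on this disc, with $\Gamma=I$ and $N=N_0=P$, keeping the torsor on the collar. At the first step $V$ is the Frattini quotient of $P$, and we may add to the chosen element of $M$ any element that is small on the collar.

Put $u^m=s$, where $m$ is the order of $c$. Let $(v_i)$ be a basis of $V\otimes\mathbf K$ made of eigenvectors of $c$. We add $\varepsilon\sum v_iu^{-\nu_i}$, where $\varepsilon$ is small and the $\nu_i$ are large distinct integers prime to $p$. Their classes modulo $m$ are chosen so that the sum is equivariant. Every nonzero $\mathbf F_p$-linear form on $V$ then gives an Artin–Schreier equation with a pole of order prime to $p$. So the wild inertia group maps onto $V$, and hence equals $P$. The last assertion holds because the $J$-torsor was connected over the collar. This proves (a).

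**Proposition 1.5.** *Let $\mathbf K$ be the tilt of $\mathbf C_p$. In a finite group $\Gamma$, let $c=x_1\cdots x_n$ be a $p'$-element, where each $x_i$ has order $p$ or order prime to $p$. There is a $\Gamma$-torsor on the complement of finitely many $\mathbf K$-points of $\mathbf P^1$ which has $\langle c\rangle$ as an inertia group at $0$, and whose other inertia groups are conjugate to subgroups of the groups $\langle x_i\rangle$.*

By the Riemann existence theorem there is a $\Gamma$-cover of the line over $\mathbf C_p$ with inertia groups $\langle c\rangle$ at $0$ and $\langle x_i\rangle$ at points $a_i\in\mathbf C_p^\times$, and unramified elsewhere.

We use [Sc, 8.5]. The line over $\mathbf K$, with its étale topology, is the inverse limit of the line over $\mathbf C_p$ under $t\mapsto t^p$. The projection $\pi$ is continuous, preserves $|t|$, and sends a $\mathbf K$-point $x$ to $x^\sharp$. A torsor on an open set $\Omega$ therefore pulls back to a torsor on $\pi^{-1}(\Omega)$. This operation commutes with induction from subgroups, and it preserves the equation $u^m=t$ for $m$ prime to $p$. The fibre $\Sigma_i=\pi^{-1}(a_i)$ is a compact set of $\mathbf K$-points.

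We obtain a $\Gamma$-torsor on the complement of $0$, $\infty$ and the sets $\Sigma_i$. It is trivial near $\infty$, and near $0$ it is tame with inertia group $\langle c\rangle$. In a neighbourhood of $\Sigma_i$ it is induced from $\langle x_i\rangle$.

Cover $\Sigma_i$ by finitely many small disjoint discs, with collars that lie in this neighbourhood and miss $\Sigma_i$. On each collar the $\langle x_i\rangle$-torsor has an equation $u^m=s^j$, or an equation $y^p-y=f$ with $f$ a Laurent polynomial in $s$. The same equation extends it over the disc minus its centre. Using these extensions inside the discs, we obtain the required torsor.

**1.6.** Let $\langle g\rangle$ be a cyclic group of order $m$ prime to $p$, and let $W$ be a nontrivial irreducible $\mathbf F_p$-representation of it. We show that wild ramification with group $W$ can be traded for tame ramification.

(a) *Any $W$-torsor on a collar $D^+-D$, after induction to $W\rtimes\langle g\rangle$, extends over $D^+$ minus finitely many points of $D$. The inertia groups at these points are conjugate to subgroups of $\langle g\rangle$.*

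Identify $W$ with a field $\mathbf F_{q_0}$ on which $g$ acts as a root of unity $\zeta$ of order $m'>1$. Put $e=m/m'$, and choose a primitive $m$-th root of unity $\omega$ with $\omega^e=\zeta$. The torsor has an equation $y^{q_0}-y=f$, where $f$ is a Laurent polynomial in a coordinate $s$ on $D$. Put
$$\xi=(\alpha s^j)^e,\qquad v=\xi^{q_0}-\xi+f,\qquad h=v^{m'}-f^{m'}.$$
For large $j$, the function $h$ is a polynomial in $s$. For large $|\alpha|$, it has on the collar an $m$-th root $u$ with
$$|u^e-v|\le|f|^{m'}|v|^{1-m'}<1.$$

The equations $u^m=h$ and $y^{q_0}-y=u^e$, with $g(u,y)=(\omega u,\zeta y)$, define a $W\rtimes\langle g\rangle$-torsor away from the zeros of $h$. It is tame at these zeros, since the second equation is étale. On the collar it is induced from the $W$-torsor $y^{q_0}-y=u^e$. This is the given torsor, because $u^e-f$ is the sum of $\xi^{q_0}-\xi$ and a small function. This proves (a).

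**1.7.** Assume here that $|\mathbf K^\times|=\mathbf R_{>0}$. Let $\eta_r$ be the Gauss point of the disc $|s|\le r$. Let $\Delta$ be obtained from this disc by removing finitely many open discs of radius $r$ not containing $0$. Let $Y$ be a torsor on $\Delta-0$ whose components over $\mathbf K((s))$ have equations
$$u^m=s,\qquad y^{q_0}-y=au^{-\nu}+(\text{terms of lower pole order}).\tag{$*$}$$
Here $q_0$ is a power of $p$, and $m,\nu$ are prime to $p$. We show:

(a) *if $|a|>r^{\nu/m}$, then the inertia groups of $Y$ over $\eta_r$ are nontrivial.*

We may assume that $r=1$. Suppose that these inertia groups are trivial. Choose $\epsilon\in(0,1)$ such that, on $0<|s|\le\epsilon$, the equations $(*)$ are valid and the term $au^{-\nu}$ dominates and has absolute value greater than $1$.

Substitute $s=v^{mj}$, with $j$ prime to $p$, and normalize. The inertia groups over the Gauss point remain trivial, and $\Delta$ is replaced by an affinoid of the same kind. Near $v=0$ the cover now has $d$ components, say. Each has an equation $y^{q_0}-y=f$ with $|f|=|a||v|^{-\nu j}$.

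Let $A$ and $B$ be the rings of functions bounded by $1$ on the base and on the cover. By the finiteness theorem of Grauert and Remmert [BGR, 6.4], $B$ is finite over $A$. Its reduction is torsion free over the reduction of $A$, which is a principal ideal domain. So $B$ is free over $A$.

The discriminant $\mathfrak d$ of $B$ vanishes only at $v=0$, and there to order $d(q_0-1)(\nu j+1)$. It has absolute value $1$ at the Gauss point, where the residual extension is separable. Hence, at the Gauss point of the disc $|v|\le\rho$, where $\rho=\epsilon^{1/mj}$, we have
$$|\mathfrak d|=\rho^{d(q_0-1)(\nu j+1)}.$$

The elements of $B$ are integral at this point, so $|\mathfrak d|$ is at most the absolute value of the discriminant of the valuation rings there. For each component the residual extension is purely inseparable of degree $q_0$. So $1,y,\dots,y^{q_0-1}$ is an orthogonal basis, with discriminant $\pm1$ and with $|y|=|f|^{1/q_0}$. The discriminant of the valuation rings therefore has absolute value $|f|^{-d(q_0-1)}$.

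Comparing the two values, we obtain $\rho^{\nu j+1}\le\rho^{\nu j}/|a|$, that is, $|a|\le\epsilon^{-1/mj}$. Letting $j\to\infty$ gives $|a|\le1$, a contradiction. This proves (a).

## 2. Admissible elements

**2.1.** Fix a finite group $H$. An *$H$-cover* is an $H$-torsor on the affine line, and its *inertia groups* are those at infinity.

The existence of an $H$-cover with given monodromy and inertia groups does not depend on the algebraically closed ground field of characteristic $p$. Indeed, the compactified cover spreads out over an $\bar{\mathbf F}_p$-variety. Over a dense open set, the fibres are smooth covers of $\mathbf P^1$ with the same stabilizers of components and of points. We may therefore choose the field $\mathbf K$ freely in each construction.

Let $N\subset H$ be a $p$-group, and let $g$ be a $p'$-element normalizing it. We call $g$ *$N$-admissible* if some $H$-cover has an inertia group $J$ with $JN=N\langle g\rangle$. Pulling back by $t\mapsto t^j$ shows that the powers of $g$ are then $N$-admissible. So are its conjugates under the normalizer of $N$. Also $g$ is $N'$-admissible for every $p$-group $N'\supset N$ that it normalizes.

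For the rest of this section let $\Gamma\subset H$ be a subgroup in which $N$ is normal. A $\Gamma/N$-torsor on a collar $D^+-D$ is *fillable* if it has the form $\tau/N$, where $\tau$ is a $\Gamma$-torsor whose induced $H$-torsor extends over $D^+$. We call such an extension a *filling*. We have:

(a) *if $g\in\Gamma$ is $N$-admissible, then any torsor on a collar which is induced from the image of $\langle g\rangle$ in $\Gamma/N$ is fillable.*

Indeed, near infinity the $H$-cover in the definition is induced from a $J$-torsor. Modulo $N$, this is a connected Kummer torsor. Its pullbacks by the maps $t\mapsto t^j$ give all Kummer torsors with the same group. It remains to rescale $t$ so that the collar lies near infinity.

**2.2.** Let $c\in\Gamma$ be a $p'$-element. A *$c$-datum* is a $\Gamma/N$-torsor $Z$ on $X-b$, for some domain $X$, which is fillable on all collars and has the image of $\langle c\rangle$ as an inertia group at $b$. We call it *connected* if it is connected over the complement of $b$ and the collars. We show:

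(a) *if a $c$-datum exists, then $c$ is $N$-admissible;*

(b) *let $Z$ be a connected $c$-datum, and let $P$ be a subgroup normalized by $c$ whose $\Gamma$-conjugates generate $N$. Then there is an $H$-cover of $\mathbf P^1-b$ with inertia group $P\langle c\rangle$. It is induced from a connected $\Gamma$-torsor over $X-b$, and it consists of any prescribed fillings over the discs.*

Apply 1.3, taking for $\tau$ the $\Gamma$-torsors that come with the fillings. In (a) we take $P=N$. Inducing the resulting torsor $Y$ to $H$ and gluing in the fillings, we obtain an $H$-cover. This proves (a).

In (b) we first use 1.4(a) to make the inertia group of $Y$ equal to $P\langle c\rangle$. The monodromy group of $Y$ then contains $P$ and maps onto $\Gamma/N$. Since $N$ acts trivially on its Frattini quotient, the conjugates of $P$ under the monodromy group generate that quotient. So the monodromy group contains $N$ and equals $\Gamma$. This proves (b).

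**2.3.** We show:

(a) *a $p'$-element $c\in\Gamma$ which is a product of $N$-admissible elements of $\Gamma$ is $N$-admissible.*

Take the torsor given by 1.5 for this product. Divide it by $N$, and remove small discs around the branch points other than $b=0$. By 2.1(a) the result is a $c$-datum, so 2.2(a) applies.

**2.4.** Assume that $\Gamma$ is generated by $N$ and its $N$-admissible elements. We show:

(a) *any $c$-datum can be made connected by changing it inside a disc on which it is trivial. If $c$ is $N$-admissible, then a connected $c$-datum exists.*

Inside the disc choose disjoint smaller discs, one for each $N$-admissible element $g\in\Gamma$. In the disc for $g$, insert the $\langle g\rangle$-torsor $u^m=(s-a)/s$. For small $a$ it is trivial on the collar of that disc. Then remove small discs around $0$ and $a$. The new collars are fillable by 2.1(a). The monodromy group of the new datum contains the images of all the elements $g$, so the datum is connected.

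For the last assertion, start from a Kummer torsor with group $\langle c\rangle$, branched at $b$ and at one other point, and remove a disc around the other point.

**Proposition 2.5.** *Let $N\subset N'$ be normal $p$-subgroups of $\Gamma$. Assume that $\Gamma$ is generated by $N'$ and its $N'$-admissible elements. Assume that on each chief factor of $\Gamma$ between $N$ and $N'$, some $N$-admissible element of $\Gamma$ acts nontrivially. Then every $N'$-admissible element of $\Gamma$ is $N$-admissible.*

Suppose first that $N'/N$ is a chief factor. Let $g$ be an $N$-admissible element that acts nontrivially on it, and let $W\subset N'/N$ be a nontrivial irreducible $\langle g\rangle$-submodule. The $\Gamma$-conjugates of $W$ generate $N'/N$.

Let $c$ be $N'$-admissible. By 2.4(a) there is a connected $c$-datum $Z'$ with group $\Gamma/N'$. Its collars carry $\Gamma$-torsors $\tau_i$ that have fillings. Remove in addition a small disc around $b$. On the new collar, lift $Z'$ to the torsor induced from a Kummer torsor with group $\langle c\rangle$.

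Choose a point $b'$ of the domain outside the collars. Apply 1.3 at $b'$ to the group $\Gamma/N$, its normal subgroup $N'/N$ and the subgroup $W$, with trivial tame part. We obtain a $\Gamma/N$-torsor which agrees with the torsors $\tau_i/N$ and with the Kummer torsor on the collars, and which has an inertia group in $W$ at $b'$.

Extend it by the Kummer torsor over the punctured disc around $b$. By 1.6(a), we can replace it near $b'$ by a torsor whose inertia groups are conjugate into the image of $\langle g\rangle$. Remove small discs around these new branch points. By 2.1(a) we now have a $c$-datum with group $\Gamma/N$. So $c$ is $N$-admissible by 2.2(a).

In general, choose $N\subset N''\subset N'$ with $N'/N''$ a chief factor. By the case just treated, the $N'$-admissible elements are $N''$-admissible. The subgroup generated by $N''$ and the $N''$-admissible elements is normal. It contains the commutators of $N'$ with an element that acts nontrivially on $N'/N''$. Hence it contains $N'$, and so equals $\Gamma$. We conclude by induction on $|N'/N|$.

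## 3. The main results

**Theorem 3.1.** *Let $G,F$ be as in 0.1, with $q\ge4$. Let $H$ be the quotient of $G^F$ by a central subgroup. Every subgroup $P\rtimes C$ of $H$, with $P$ a nontrivial $p$-group and $C$ cyclic of order prime to $p$, is an inertia group of a connected $H$-cover.*

The proof is given in 3.2–3.4. The centre of $G^F$ has order prime to $p$. So $P$ lifts uniquely to a $p$-subgroup of $G^F$, and this subgroup is normalized by any lift of a generator of $C$. Passing to quotient covers, we may therefore assume that $H=G^F$.

Fix an $F$-stable Borel subgroup $B=TU$ with $F$-stable maximal torus $T$. Let $\zeta$ be a generator of $\mathbf F_q^\times$. If $a$ is an $F$-orbit of simple roots, or consists of one dominant root, let $G_a$ be the subgroup generated by the root subgroups for $\pm\alpha$, $\alpha\in a$. It is simply connected, of type $A_1\times\dots\times A_1$ or $A_2$. Let $B_a=T_aU_a$ be its intersection with $B$. The group $T_a^F$ is cyclic. The group $T^F$ is the product of the groups $T_a^F$, where $a$ runs over the orbits of simple roots.

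**3.2.** Choose $\alpha\in a$. The line $\beta(t)=x_\alpha(t)\dot s_\alpha$ is the cross-section of [HL] for the twisted Coxeter element of $G_a$. Consider the $G_a^F$-torsor $g^{-1}F(g)=\beta(t)$ over this line. We show:

(a) *this torsor has an inertia group at infinity which lies in $B_a^F$ and maps onto $T_a^F$. Hence the elements of $T_a^F$ are $U_a^F$-admissible.*

Let $\mathfrak o=\mathbf K[[t^{-1}]]$, with maximal ideal $\mathfrak m$. With a suitable choice of $\dot s_\alpha$, a computation in $SL_2$ gives
$$\beta(t)=x_{-\alpha}(t^{-1})\,\alpha^\vee(t)\,x_\alpha(-t^{-1}).$$
For $u\in U_a^-(\mathfrak m)$, write $x_\alpha(-t^{-1})F(u)=u'v$ with $u'\in U_a^-(\mathfrak m^q)$ and $v\in B_a(\mathfrak o)$. Then
$$\beta(t)F(u)=\Phi(u)\,\alpha^\vee(t)\,v,\qquad \Phi(u)=x_{-\alpha}(t^{-1})\,\alpha^\vee(t)u'\alpha^\vee(t)^{-1}.$$

Conjugation by $\alpha^\vee(t)$ lowers the valuation of each root coordinate of $U_a^-$ by at most one. So $\Phi$ preserves $U_a^-(\mathfrak m)$, and it turns congruences modulo $\mathfrak m^j$ into congruences modulo $\mathfrak m^{qj-1}$. It therefore has a fixed point $u$, and $u^{-1}\beta(t)F(u)=\alpha^\vee(t)v$.

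Hence the torsor is induced from $B_a^F$ at infinity. Its quotient with group $T_a^F$ is the Lang torsor of $\alpha^\vee(t)$ times an element of $T_a(\mathfrak o)$. This quotient has the equation $y^{q^{|a|}-1}=t$, so it is connected. This proves (a).

**3.3.** We show:

(a) *if $N\ne1$ is a normal $p$-subgroup of $B^F$, then every element of $T^F$ is $N$-admissible.*

The group $N$ meets the centre of $U^F$ nontrivially. By [GLS, 3.3.1], this centre is the root subgroup of the highest root, except in types $B_n,C_n,F_4$ for $p=2$ and in type $G_2$ for $p=3$. In these cases it is the product of the root subgroups of the two dominant roots.

For a dominant root $\theta$, the $T^F$-module $U_\theta^F\cong\mathbf F_q$ is irreducible, since $\theta^\vee(\zeta)$ acts as $\zeta^2$. In the exceptional cases the two modules are not isomorphic, because there is a simple coroot whose value at $\zeta$ acts trivially on just one of them. So $N$ contains a central root subgroup $U_\theta^F$, and we may assume that $N=U_\theta^F$.

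The $N$-admissible elements of $T^F$ form a subgroup $T_0$, by 2.3(a) applied to $NT^F$. It contains $\theta^\vee(\zeta)$, by 3.2(a). Let $a$ be an orbit of simple roots. We claim:

(b) *suppose that there is an $F$-fixed cocharacter $\nu$ with $\nu(\zeta)\in T_0$, such that $q-1$ does not divide $\langle\gamma,\nu\rangle$ for any positive root $\gamma\ne\theta$ of $G_a$. Then $T_a^F\subset T_0$.*

Put $N'=U_a^FN$ and $\Gamma=N'T_0T_a^F$. The elements of $T_0$ and of $T_a^F$ are $N'$-admissible, by 3.2(a). The element $\nu(\zeta)$ acts on the root factors of $N'/N$ by the scalars $\zeta^{\langle\gamma,\nu\rangle}\ne1$. So it acts nontrivially on every chief factor of $\Gamma$ between $N$ and $N'$. Now (b) follows from 2.5.

First take for $a$ an orbit which is not orthogonal to $\theta$, and take $\nu=\theta^\vee$. The pairings in (b) are $1$ or $2$, so $T_a^F\subset T_0$.

Next, suppose that $T_{a'}^F\subset T_0$ and that $a$ is adjacent to $a'$ in the Dynkin diagram. Take $\nu=\sum_{\alpha\in a'}\alpha^\vee$. The pairings are now $-1$, $-2$ or $-3$. So (b) applies, unless $q=4$ and the value $-3$ occurs. That value occurs only in the step from the short to the long node of $G_2$, or from the outer nodes to the central node of ${}^3D_4$. For $q=4$ the root $\theta$ is then the highest root, and we start at the long node, respectively at the central node. So this step is never needed.

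Since the Dynkin diagram is connected, $T_0=T^F$. This proves (a).

**3.4.** We now prove Theorem 3.1. Let $c$ generate $C$. By the theorem of Borel and Tits [BT], there is a proper $F$-stable parabolic subgroup $Q$ which contains $c$ and whose unipotent radical contains $P$. After conjugation we may assume that $Q\supset B$. Put $\Gamma=Q^F$, and let $N$ be the subgroup generated by the $\Gamma$-conjugates of $P$. This is a nontrivial normal $p$-subgroup of $B^F$, so 3.3(a) applies to it.

The group $\Gamma$ is generated by $T^F$ and the relative root subgroups that it contains. Each of these root subgroups is conjugate to some $U_a^F$ under the normalizer of $T$ in $G^F$. We have $U_a^F=[U_a^F,T_a^F]$, because $\big(\sum_{\alpha\in a}\alpha^\vee\big)(\zeta)$ acts on each root factor of $U_a^F$ by $\zeta$ or $\zeta^2$. Hence $\Gamma$ is generated by the conjugates of $T^F$, and so by $N$-admissible elements.

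By 2.3(a), the element $c$ is $N$-admissible. By 2.4(a) and 2.2(b), there is a $G^F$-cover with inertia group $P\rtimes C$ whose monodromy group contains $Q^F$. This monodromy group is therefore $Q_1^F$ for some parabolic subgroup $Q_1$.

If $Q_1\ne G$, then $Q_1^F$ maps onto the group of rational points of the torus $Q_1/[Q_1,Q_1]$. This group is nontrivial and has order prime to $p$. That is impossible, since the line has no nontrivial tame covers. So the cover is connected, and Theorem 3.1 is proved.

We turn to arbitrary finite groups. A proper subgroup $\Gamma\subset H$ is *strongly $p$-embedded* if $p$ divides $|\Gamma|$ and $\Gamma\cap h\Gamma h^{-1}$ has order prime to $p$ for all $h\notin\Gamma$. We write $O_p(\Gamma)$ for the largest normal $p$-subgroup of $\Gamma$.

**Theorem 3.5.** *Let $\Gamma$ be a strongly $p$-embedded subgroup of a finite group $H$. Let $x\in O_p(\Gamma)$ be an element of order $p$ whose conjugates generate $H$. Every subgroup $P\rtimes C$ of $H$, with $P$ a $p$-group containing $x$ and $C$ cyclic of order prime to $p$, is an inertia group of a connected $H$-cover.*

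The proof is given in 3.6–3.8. The group $\Gamma$ contains the normalizer of each of its nontrivial $p$-subgroups. Hence it contains a Sylow subgroup of $H$, and it contains $P\rtimes C$. Every nontrivial $p$-subgroup of $H$ has exactly one fixed point on $H/\Gamma$.

By 1.4(a) we may replace $P$ by $P\cap O_p(\Gamma)$. Let $N$ be the $p$-group generated by the $\Gamma$-conjugates of $P$. If $hxh^{-1}\in\Gamma$, then $h\in\Gamma$, and so $hxh^{-1}\in N$.

**3.6.** Let $g\in\Gamma$ be a $p'$-element, of order $m$. Choose a minimal nontrivial $\langle g\rangle$-stable subgroup $V$ of the centre of $N$. We show:

(a) *there is a connected $H$-torsor $Y$ on the complement of finitely many points $b_0,\dots,b_n\ne\infty$ of $\mathbf P^1$ with the following properties.*

- *An inertia group at $b_0$ is $V\langle g\rangle$. The inertia groups at the other points $b_i$ are conjugate to $\langle x\rangle$.*
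- *At $b_i$ the torsor has equations of the form 1.7$(*)$, with $s=t-b_i$ and with leading coefficient $a_i$.*
- *The coefficients $a_0,\dots,a_n$ are algebraically independent over $k_0=\bar{\mathbf F}_p(b_0,\dots,b_n)$.*

Write $g$ as a product of conjugates of $x$, and take the torsor given by 1.5, with $b_0=0$. The construction there leaves $\infty$ unramified. We modify this torsor in three ways.

First, in a disc on which it is trivial, choose disjoint smaller discs, one for each conjugate of $\langle x\rangle$. Insert in each of them a torsor $y^p-y=a_is^{-1}$ under that conjugate. This makes the torsor connected.

Second, at each of the remaining wild branch points, add a term $a_is^{-\nu}$ to the Artin–Schreier equation, with $\nu$ large and prime to $p$.

Third, near $b_0$, identify $V$ with a field $\mathbf F_{q_0}$ and adjoin the equation $y^{q_0}-y=a_0u^{-\nu}$ to the equation $u^m=s$. Here $\nu$ is prime to $p$, and its class modulo $m$ is chosen so that the resulting group is $V\rtimes\langle g\rangle$.

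If the $a_i$ are small enough, none of these changes affects the collars of the discs in which it is made. So the $a_i$ can be chosen algebraically independent over $k_0$. This proves (a).

**3.7.** The cover $Y$ is algebraic, so it is defined over a countable algebraically closed field. Choose an absolute value on this field which is trivial on $k_0$ and satisfies $|a_i|>1$ for all $i$. Extend scalars to a complete algebraically closed field with value group $\mathbf R_{>0}$. From now on $\mathbf K$ denotes this new field. We show:

(a) *there is a domain $X$, containing the points $b_i$ outside its collars, over which $Y$ is induced from a $\Gamma$-torsor $Y_\Gamma$.*

We have $|b_i-b_j|=1$ for $i\ne j$. Let $\mathcal T$ be the compact tree formed by the points $b_i$ and the Gauss points of the discs $|t-b_i|\le r$, for $0<r\le1$. By 1.7(a), the inertia groups over each of these Gauss points are nontrivial. They are $p$-groups, since the value group is divisible, and they are normal in the decomposition groups.

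So the decomposition group over any point $\eta$ of $\mathcal T$, including the points $b_i$, has a nontrivial normal $p$-subgroup. It therefore has exactly one fixed point on $H/\Gamma$. This means that there is exactly one point over $\eta$ at which $Y/\Gamma\to\mathbf P^1$ is a local isomorphism.

By uniqueness, these points form a continuous section over $\mathcal T$. It extends to a section over a neighbourhood of $\mathcal T$. Any such neighbourhood contains the complement of finitely many disjoint closed discs that miss $\mathcal T$. Enlarging these discs slightly, we obtain $X$. This proves (a).

For $i\ge1$, an inertia group of $Y_\Gamma$ at $b_i$ is generated by a conjugate of $x$ that lies in $\Gamma$. So it is contained in $N$. An inertia group at $b_0$ is an $H$-conjugate of $V\langle g\rangle$ contained in $\Gamma$, and hence a $\Gamma$-conjugate of it.

Therefore $Y_\Gamma/N$ extends over $b_1,\dots,b_n$. It is a $g$-datum, with fillings given by $Y$ itself. By 2.2(a) we obtain:

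(b) *every $p'$-element of $\Gamma$ is $N$-admissible.*

**3.8.** The group $\Gamma$ is generated by $N$ and its $p'$-elements. Otherwise there would be a nonzero homomorphism $\Gamma\to\mathbf F_p$ vanishing on $N$. Since $\Gamma$ is strongly $p$-embedded, the double coset formula for the transfer shows that restriction $H^1(H,\mathbf F_p)\to H^1(\Gamma,\mathbf F_p)$ is bijective. So the homomorphism would extend to $H$. It would vanish on all conjugates of $x$, and hence be zero, which is a contradiction.

Now perform 3.6 and 3.7 with $g$ a generator of $C$. By 3.7(b) and 2.4(a), we can make the datum $Y_\Gamma/N$ connected while keeping its original collars and fillings. Then 2.2(b) gives an $H$-cover $Y'$ with inertia group $P\rtimes C$.

Let $H_0\supset\Gamma$ be the stabilizer of the component of $Y'$ that contains the connected $\Gamma$-torsor of 2.2(b). On each original disc, this component gives a reduction of the filling to $H_0$. This reduction extends the one defined by $Y_\Gamma$ on the collar. So these reductions and $Y_\Gamma$ glue to a reduction of $Y$ to $H_0$. Since $Y$ is connected, $H_0=H$. Theorem 3.5 is proved.

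## 4. Applications

**4.1.** We deduce cases (ii) and (iii) of 0.2. Let $I=P\rtimes C$ satisfy the conditions of the conjecture. Choose an element $x\in P$ of order $p$ and a Sylow subgroup $S\supset P$. In both cases the conjugates of $x$ generate $H$. If $H=\langle x\rangle$, the cover $y^p-y=t$ has inertia group $I$. Assume that $H\ne\langle x\rangle$.

If $S$ is cyclic, let $\Gamma$ be the normalizer of $\langle x\rangle$. It has a unique subgroup of order $p$. If instead distinct Sylow subgroups intersect trivially, let $\Gamma$ be the normalizer of $S$. In either case $\Gamma$ is strongly $p$-embedded and $x\in O_p(\Gamma)$. So Theorem 3.5 applies.

In particular, the inertia conjecture holds for the following groups:

(a) *the alternating groups $A_n$ with $p\le n<2p$, for every odd $p$;*

(b) *the simple groups $PSL_2(r)$, for every prime power $r$ and every odd $p$;*

(c) *the simple Suzuki groups, for every $p$, and the simple Ree groups ${}^2G_2(3^{2n+1})$, for $p=3$.*

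**4.2.** We return to the setting of 0.1, with $q\ge4$. Every $G$-torsor on the affine line over $k$ is trivial. Indeed, it is generically trivial by Steinberg's theorem [St], so it reduces to a Borel subgroup, and torsors under a connected solvable group on the line are trivial. Hence every $G^F$-cover is the pullback of the Lang map along a polynomial curve in $G$. Theorem 3.1 can therefore be restated as follows.

(a) *Let $I$ be a subgroup of $G^F$. There is an element $\beta\in G(k[t])$ such that the equation $g^{-1}F(g)=\beta$ has Galois group $G^F$ over $k(t)$ and Galois group $I$ over $k((t^{-1}))$ if and only if $I$ is an extension of a cyclic group of order prime to $p$ by a nontrivial $p$-group.*
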